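\documentclass[11pt,oneside]{amsart}
\usepackage[text={5.8in,8.6in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\Part}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\Step}[1]{\smallskip\noindent{\it #1}}

\begin{document}

\title{A homology sphere for every embedding number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 1$ we construct infinitely many hyperbolic homology 3-spheres
that embed smoothly in $\#_n S^2\times S^2$ but not in $\#_{n-1}S^2\times S^2$.
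The case $n=1$ is McDonald's answer to K3 problem 4.28b.
\end{abstract}
\maketitle

The embedding number of a 3-manifold is the least $n$ for which it embeds
smoothly in $\#_n S^2\times S^2$. For homology spheres, odd values pose a special
difficulty. Both sides of an embedding have even unimodular intersection forms,
and hence even $b_2$. So if $n$ is odd, doubling the smaller side puts the
3-manifold in a spin manifold with $H_1=0$ and $b_2\leq 2n-2$, and an obstruction
has to see more than homology. McDonald \cite{McD1,McD2} used the fundamental
group to realize the value $1$, which answered K3 problem 4.28b \cite{K3}.
Earlier, Aceto, Golla and Larson \cite{AGL} realized some small even values,
including $2$, $8$ and $10$, and showed that the embedding numbers of homology
spheres are unbounded. Their exact calculations of arbitrarily large values
assume the 11/8-conjecture. We realize every value unconditionally.

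\begin{thm}
For every $n\geq1$ there are infinitely many hyperbolic integer homology
3-spheres that embed smoothly in $\#_nS^2\times S^2$, but in no closed simply
connected spin 4-manifold with $b_2<2n$.
\end{thm}

The even case is a short consequence of Rokhlin's theorem and a recent inequality
of Daemi, Liu and Miller Eismeier \cite{DLM}. For the odd case we also need an
$SU(2)$ representation that extends over both sides of any smaller embedding.
Results of Taubes \cite{Tau87}, Daemi \cite{Dae} and Nozaki--Sato--Taniguchi
\cite{NST} produce representations on \emph{definite} 4-manifolds, but here the
two sides are usually indefinite. The main new step, Proposition~\ref{flat},
produces them when $b^+\leq3$. It combines the small energy instantons of
Fintushel--Stern and Furuta \cite{FS85,FS90,Fur} with a mod 2 count of the kind
introduced by Donaldson \cite{Don86}, which also underlies the invariant $q_3$ of
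\cite{Fro,DLM}. Two further ideas are adapted from McDonald: controlling the
representation through the fundamental group of an auxiliary cobordism
\cite{McD1}, and obtaining the embedding by one surgery on a double \cite{McD2}.

All manifolds are smooth and oriented. A \emph{filling} of a homology sphere $Y$
is a compact connected 4-manifold $A$ with $\partial A=Y$ and $H_1(A;\Z)=0$. We
write $H$ for the hyperbolic form and $E_8$ for the negative definite one. For an
$SU(2)$ connection $A$ on a 4-manifold, the \emph{energy} is
$\cE(A)=(\|F_A^-\|^2-\|F_A^+\|^2)/8\pi^2$. The trivial connection is $\theta$.
The Chern--Simons invariant is normalized so that $\cs(\theta)=0$ and a connection
on $\R\times Z$ running from $\beta$ to $\beta'$ has energy
$\cs(\beta')-\cs(\beta)$ mod $\Z$.

\Part{Part 1: The cobordism.}
We describe a Seifert manifold over $S^2$ by its unnormalized invariants, whose
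sum is the Euler number. The Brieskorn sphere $\Sigma(a_1,a_2,a_3)$, oriented as
the link of a singularity, has Euler number $-1/a_1a_2a_3$, and two of its regular
fibers have linking number $a_1a_2a_3$. For an integer $\ell\geq0$ put
\[
s=36\ell+17,\quad q=78\ell+37,\quad m=264\ell+125,\quad
u=13\ell+4,\quad v=88\ell+49 .
\]
Expanding gives $m=2q+3s$, $\;m(s+3)-3sv=1$ and $2um+2vq-qm=1$. The last two
identities show that
\begin{align*}
\Sigma_0=\Sigma_3&=\Big(-\frac13,\,-\frac1s,\,\frac vm\Big)=\Sigma(3,s,m),\\
\Sigma_1&=\Big(-\frac vm,\,-\frac uq,\,\frac12\Big)=\Sigma(2,q,m),\\
\Sigma_2&=\Big(-\frac12,\,\frac{q-u}q,\,-\frac vm\Big)=\Sigma(2,q,m).
\end{align*}
Let $d_i$ be the product of the multiplicities of $\Sigma_i$, and let
$\kappa_i=1/4d_i$. From $m=2q+3s$ we get
\begin{equation}\label{kappa}
\kappa:=\kappa_0+\kappa_1+\kappa_2+\kappa_3=\frac1{12sq},
\qquad\text{and}\qquad \kappa<5\kappa_i\ \text{ for all } i,
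\end{equation}
where the inequality holds because $\kappa/\kappa_0=m/q<4$ and
$\kappa/\kappa_1=2m/3s<5$.

Consecutive manifolds in the list have singular fibers with opposite invariants,
namely $\pm v/m$, then $\pm1/2$, then $\mp v/m$. Call these fibers
$\gamma_i^-\subset\Sigma_{i-1}$ and $\gamma_i^+\subset\Sigma_i$, for $i=1,2,3$.
Their fibered neighborhoods are related by an orientation reversing
diffeomorphism that preserves the oriented fibers. Use these maps to glue the four
products $\Sigma_i\times[0,1]$ along solid tori in $\Sigma_i\times\{1\}$, and call
the result $N$. With $Z_i=-\Sigma_i$, we have
\[
\partial N=Z_0\sqcup Z_1\sqcup Z_2\sqcup Z_3\sqcup\Sigma .
\]
Here $\Sigma$ is the Seifert manifold with the six remaining invariants. Its
multiplicities are $3,3,s,s,q,q$, and its Euler number is $-4\kappa=-1/3sq$. In
particular it is a rational homology sphere. The group $G=\pi_1(N)$ is the free
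product of the groups $G_i=\pi_1(Z_i)$ modulo the relations
$\gamma_i^-=\gamma_i^+$. We fix paths from a base point to the $Z_i$ that realize
this description.

\begin{lem}\label{N}
\begin{enumerate}
\item $H_1(N)=0$, and $H_2(N)$ is positive definite of rank $3$.
\item Each singular fiber of $\Sigma_i$ normally generates $G_i$, and $G$ is
normally generated by one element.
\item Every flat $SU(2)$ connection on $\Sigma$ has $\cs\in\kappa\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Mayer--Vietoris gives $H_1(N)=0$ and $H_2(N)=\Z^3$. A regular fiber in the
$i$th gluing region bounds a surface in $\Sigma_{i-1}$ and another in $\Sigma_i$.
Let $w_i$ be their difference. The linking numbers of regular fibers give
$w_i^2=d_{i-1}+d_i$, $\;w_i\cdot w_{i+1}=-d_i$ and $w_1\cdot w_3=0$. Hence
$(\sum n_iw_i)^2=\sum_{i=0}^3d_i(n_{i+1}-n_i)^2$ with $n_0=n_4=0$, which is
positive definite.

(2) Killing a singular fiber kills the regular fiber, and leaves a cyclic group
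whose order divides two coprime multiplicities. So it kills $G_i$. Killing
$\gamma_2^\pm$ therefore kills $G_1$ and $G_2$, and then $G_0$ and $G_3$.

(3) Every multiplicity divides $3sq$ and the Euler number is $-1/3sq$, so the
standard presentation of $H_1(\Sigma)$ shows that the regular fiber is
nullhomologous. It thus has trivial holonomy for an abelian connection. Being
central, it has holonomy $\pm1$ for an irreducible one. In both cases the adjoint
connection extends flatly over the mapping cylinder of $\Sigma\to S^2$ with its
cone points removed. This is a cobordism to lens spaces of orders $3$, $s$ and
$q$. On a lens space of order $a$, the Chern--Simons invariant associated with
$p_1$ of a flat $SO(3)$ connection lies in $\frac1a\Z$, as one sees by lifting to
$S^3$. Since $p_1=-4c_2$, we get $4\cs\in\frac1{3sq}\Z$.
\end{proof}

\Part{Part 2: Trajectories.}
We use the standard transversality, compactness, index and gluing theory for
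instantons on manifolds with cylindrical ends \cite[Chapters 3--5]{Don02}. We also
use two facts from \cite{FS90} (see also \cite{KK}). All flat connections on $Z_i$
are nondegenerate, and each irreducible one has
\begin{equation}\label{cs}
\cs\equiv e^2\kappa_i \pmod \Z
\end{equation}
for an integer $e$ that is divisible by none of the three multiplicities.

On each $Z_i$ fix, once and for all, a small holonomy perturbation $\pi_i$ that
vanishes near the flat connections and makes the trajectories between them
regular. The gradient of $\pi_i$ is bounded and $L^2$-Lipschitz, with constants
proportional to the norm of $\pi_i$ \cite[\S3]{KM}. By nondegeneracy and Uhlenbeck
compactness, a connection $B$ with small curvature lies within $C\|F_B\|_{L^2}$
of a flat one. We may therefore assume that
$\|\nabla\pi_i(B)\|_{L^2}\leq\frac1{10}\|F_B\|_{L^2}$ for all $B$. Then there are
no new critical points, and every solution of the perturbed equation on a slab
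$[a,b]\times Z_i$ satisfies
\begin{equation}\label{coercive}
\|F_A\|^2\leq16\pi^2\,\cE(A).
\end{equation}
This remains true if the perturbation is multiplied by a cutoff function. In
particular, the energy of a nonconstant trajectory is a positive multiple of
$\kappa_i$.

\begin{lem}\label{ends}
There is an irreducible flat connection $\alpha_i$ on $Z_i$, with
$\cs(\alpha_i)=\kappa_i$, that has the following properties.
\begin{enumerate}
\item The trajectories of energy $\kappa_i$ from $\theta$ to $\alpha_i$ have index
$1$. Modulo translation they form a finite set $\cT_i$ of odd cardinality.
\item If $\beta$ is flat, $0<\lambda<5\kappa_i$ and
$\lambda\equiv\cs(\alpha_i)-\cs(\beta)$, then $\beta=\theta$ and
$\lambda=\kappa_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the argument of \cite{FS85,FS90,Fur}, which we recall in order to
record the parity. Let $D$ be the mapping cylinder of $\Sigma_i\to S^2$, a negative
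definite orbifold, with a cylindrical end attached. Fintushel and Stern construct
an orbifold $SO(3)$ bundle on $D$ whose instantons with trivial limit have energy
$\kappa_i$. Their moduli space has dimension $R(\Sigma_i)$ and contains exactly one
reducible. By \cite{NZ} we have $R(\Sigma_i)=2b-3$, where $b$ is $1/d_i$ plus the
sum of the fractional parts of the Seifert invariants. Each of our lists has two
entries in $(-1,0)$ and one in $(0,1)$, so $b=2$. After a small perturbation in
the interior of $D$, the moduli space is thus a 1-manifold whose only boundary
point is the reducible.

A bubble carries energy at least $1/m$, so none can form. Any energy lost along
the cylinder is a positive multiple of $\kappa_i$, and so is all of the energy.
Each end of the moduli space therefore consists of a flat connection on $D$,
followed by one trajectory on $\R\times\Sigma_i$ from its limit $\alpha$ to
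$\theta$. The isotropy at the cone points is nontrivial, so $\alpha$ is
irreducible. The flat connection on $D$ is determined by $\alpha$. It is regular
of index $0$, because an irreducible representation of a triangle group has no
adjoint cohomology, and so it persists under the perturbation. Hence the
trajectories have index $1$. They form a finite set modulo translation, since they
cannot break. By gluing, each $\alpha$ that occurs contributes one end for each of
its trajectories. The total number of ends is odd, so some $\alpha$ has an odd
number of them. Reversing the $\R$ direction gives (1).

(2) Write $\lambda=l\kappa_i$ with $1\leq l\leq4$. If $\beta$ were irreducible,
then \eqref{cs} would give $1-l\equiv e^2$ mod $4d_i$. For $i=0,3$ we have
$3\nmid e$, so $e^2\equiv1$ or $4$ mod $12$. For $i=1,2$ the integer $e$ is odd, so
$e^2\equiv1$ mod $8$. Neither is compatible with $1-l\in\{0,-1,-2,-3\}$. So
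$\beta=\theta$, and then $l=1$.
\end{proof}

\Part{Part 3: A flat connection must exist.}
For a homology sphere $U$, let $\delta(U)$ be the least positive number congruent
mod $\Z$ to $\pm\cs(\beta)$ for some flat $SU(2)$ connection $\beta$ on $U$. It
exists because $\cs$ takes finitely many values on flat connections. We regard the
$\alpha_i$ as fixed homomorphisms $G_i\to SU(2)$, and we identify
$SO(3)=SU(2)/\pm1$ with $\mathbb{RP}^3$.

\begin{prop}\label{flat}
Let $U$ be a homology sphere with $\delta(U)>2\kappa$. Let $M$ be a compact
connected 4-manifold with $\partial M=\partial N\sqcup U$, $H_1(M;\Z)=0$ and
$b^+(M)\leq3$. Fix paths from a base point $o\in M$ to the $Z_i$, and fix
projective planes $\Pi_1,\Pi_2,\Pi_3\subset SO(3)$. Then there are a
representation $\rho\colon\pi_1(M)\to SU(2)$ and elements $g_i\in SO(3)$ such that
$\rho$ is trivial on $U$, $\;\rho|_{G_i}=g_i\alpha_ig_i^{-1}$, and
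\begin{equation}\label{planes}
g_{i-1}^{-1}g_i\in\Pi_i\qquad(i=1,2,3).
\end{equation}
\end{prop}

\begin{proof}
By summing with copies of $\mathbb{CP}^2$ we may assume that $b^+(M)=3$. Suppose
that there is no such $\rho$. We will construct a compact 1-manifold with an odd
number of boundary points.

\Step{Step 1: Moduli spaces.}
Attach cylindrical ends to $M$. Perturb the ASD equation by $\pi_i$ on the end
$Z_i$, and by a holonomy perturbation $\tau$ supported in $M$. We choose $\tau$ so
that all irreducible solutions in the spaces below are regular, and we may take it
as small as we like. By \eqref{coercive}, every finite energy solution satisfies
\begin{equation}\label{bound}
\|F_A\|^2\leq16\pi^2\,\cE(A)+C\|\tau\|^2 .
\end{equation}
For $S\subset\{0,1,2,3\}$, let $\cM_S$ be the moduli space of solutions of energy
$\sum_{i\in S}\kappa_i$ with limit $\alpha_i$ on $Z_i$ for $i\in S$, and limit
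$\theta$ on every other end. The trivial connection has index $-3(1+b^+)=-12$, and
gluing on an element of $\cT_i$ adds $1+3$. So $\cM_S$ has expected dimension
$4|S|-12$. If $S\neq\emptyset$, all its elements are irreducible. Thus $\cM_S$ is
empty for $|S|=1,2$, is a countable set for $|S|=3$, and is a 4-manifold $\cM$ for
$|S|=4$.

For small $\tau$ we have $\cM_\emptyset=\{\theta\}$. Indeed, its expected dimension
is negative, so it has no irreducible elements. As $\tau\to0$, its reducible
elements approach a flat reducible connection by \eqref{bound}, and this is
$\theta$ because $H_1(M)=0$. Finally, $\theta$ is a solution for every $\tau$. It
is isolated, uniformly in small $\tau$, because $H^1(M;\R)=0$.

Frame the adjoint bundle at $o$. For $i\in S$, the irreducible limit $\alpha_i$
provides a canonical frame at infinity on the end $Z_i$. Transporting it to $o$
along the chosen path gives an element $g_i\in SO(3)$. A change of frame at $o$
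multiplies all the $g_i$ on the left by the same element. So the $i$th condition
in \eqref{planes} makes sense on $\cM_S$ whenever $i-1,i\in S$. Set $j'=3$ for
$j=0,1$, and $j'=1$ for $j=2,3$. Then condition $j'$ does not involve $g_j$. By
Sard's theorem, after moving the planes arbitrarily little we may assume that:
\begin{itemize}
\item the conditions \eqref{planes} transversely cut out a 1-manifold
$\cN\subset\cM$;
\item if $S$ omits only $j$, then no point of $\cM_S$ satisfies condition $j'$.
\end{itemize}

\Step{Step 2: Compactness.}
Take a sequence in $\cN$. By \eqref{bound} there is too little energy for a
bubble, so a subsequence converges on compact sets to a solution $A$. On each end
some energy $\lambda\geq0$ is lost. Modulo $\Z$, it is the difference between the
Chern--Simons invariants of the original limit and of a flat connection approached
by $A$. The original limits are all nondegenerate. So if $\lambda=0$, then the
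convergence on that end is strong, and the limit and the frame at infinity are
preserved.

The losses add up to $\kappa-\cE(A)$, which is at most $\kappa+C\|\tau\|^2$ by
\eqref{bound}. For small $\tau$ this has three consequences. Nothing is lost on
$U$, since $\delta(U)>2\kappa$. By \eqref{kappa} and Lemma~\ref{ends}(2), the loss
on $Z_i$ is either zero or a single element of $\cT_i$. By Lemma~\ref{N}(3), the
loss on $\Sigma$ is either $0$ or $\kappa$.

Suppose that $\kappa$ is lost on $\Sigma$. Then nothing is lost elsewhere, so $A$
has energy zero, has limit $\alpha_i$ on each $Z_i$ and $\theta$ on $U$, and
satisfies \eqref{planes}. If this happened for a sequence of perturbations
$\tau\to0$ and of planes tending to the original ones, then the curvatures of these
connections $A$ would tend to zero in $L^2$, by \eqref{bound}. A subsequence would
converge to a flat connection, strongly on the ends $Z_i$ and $U$. Its holonomy
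would be the representation that we assumed not to exist. We may therefore fix
$\tau$ and the planes so that no energy is ever lost on $\Sigma$.

Now $A$ lies in some $\cM_S$. By Step 1, either $|S|=4$ and the subsequence
converges in $\cN$, or $S=\emptyset$. In the second case it converges to a
\emph{totally broken} solution, consisting of $\theta$ on $M$ and an element of
$\cT_i$ on each end $Z_i$.

\Step{Step 3: Gluing.}
The trivial connection is not regular, since its cokernel is
$\mathcal H^+\otimes\su\cong\su^3$. As in \cite{Tau84} and \cite[\S7.2]{DK}, we
first solve the equation modulo this cokernel. By unique continuation, there are
self-dual forms $\omega_1,\omega_2,\omega_3$, supported in a ball around $o$, that
span a complement to the image of $d^+$. For a connection with small curvature on
this ball, a frame at $o$ extends uniquely to a Coulomb trivialization over the
ball. Using this trivialization, add the term $\sum\omega_a\otimes\xi_a$ to the
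equation, with a new unknown $\xi\in\su^3$. The enlarged equation is equivariant
under change of frame, and the original one is recovered by setting $\xi=0$. The
pair $(\theta,0)$ is a regular framed solution of index zero.

All the pieces of a totally broken solution are now regular, and the new term is
smooth and supported in a fixed ball. So the usual unobstructed gluing construction
\cite[\S4.4]{Don02} applies. It identifies a neighborhood of the totally broken
solutions, among framed and possibly broken solutions of the enlarged equation,
with
\[
[0,\epsilon_0)^4\times SO(3)^4\times\cT_0\times\cT_1\times\cT_2\times\cT_3 .
\]
The coordinate $t_i\in[0,\epsilon_0)$ is the reciprocal of the $i$th neck length,
and $h_i\in SO(3)$ is the $i$th gluing parameter. The identification is an
$SO(3)$-equivariant homeomorphism, and is a diffeomorphism where all $t_i>0$. When
$t_j=0$ the $j$th trajectory is left unglued, so the solution on $M$ does not
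depend on $h_j$. The functions $\xi$ and $g_i$ are continuous on the whole
neighborhood, where on a broken end $g_i$ is defined by transport along the broken
path. We normalize $h_i$ so that $g_i=h_i$ when $t=0$.

Let $\epsilon$ be a small regular value of $\sum t_i$ on $\cN$. By Step 2, removing
the set $\{\sum t_i<\epsilon\}$ from $\cN$ leaves a compact 1-manifold. For each
element of $\prod\cT_i$, its boundary points lie in a copy of
\[
L=\big(\Delta\times SO(3)^4\big)/SO(3),\qquad
\Delta=\Big\{t_i\geq0,\ \sum t_i=\epsilon\Big\}.
\]
This is a compact 12-manifold with corners. The boundary points are the zeros, all
transverse, of a section $(\xi,\eta_1,\eta_2,\eta_3)$ of a rank 12 bundle over $L$.
Here $\xi$ is a section of the bundle associated with $\su^3$. The plane $\Pi_i$ is
the zero set of a section of the nontrivial line bundle on $SO(3)$, and $\eta_i$ is
the pullback of that section by $g_{i-1}^{-1}g_i$. For small $\epsilon$ the map
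$g_i$ is uniformly close to $h_i$. Using short geodesics, we regard $\eta_i$ as a
section of the line bundle pulled back by $h_{i-1}^{-1}h_i$.

\Step{Step 4: The count.}
Call a continuous section of this rank 12 bundle \emph{admissible} if:
\begin{itemize}
\item[(a)] on the facet $t_j=0$, both $\xi$ and $\eta_{j'}$ are independent of
$h_j$;
\item[(b)] $\xi$ and $\eta_{j'}$ have no common zero on that facet, and $\xi$ has
no zero where two of the $t_j$ vanish.
\end{itemize}
Our section satisfies (a) by Step 3. It satisfies (b) by Step 1, because a zero of
$\xi$ gives a point of $\cM_S$ with $S=\{i:t_i>0\}$.

All admissible sections have the same relative Euler number mod 2. To see this,
join two of them by the linear homotopy, which satisfies (a). On the open face
where exactly the $t_i$ with $i\in S$ are positive, $\xi$ descends to a manifold of
dimension $4|S|-4$, obtained by forgetting the $h_j$ with $j\notin S$. If $S$ omits
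only $j$, then $\eta_{j'}$ descends as well. We put the homotopy in general
position on these manifolds, relative to its ends, in order of increasing $|S|$.
For $|S|\leq2$ the domain of the homotopy has dimension at most $5$, while $\xi$
has rank $9$. For $|S|=3$ it has dimension $9$, while $(\xi,\eta_{j'})$ has rank
$10$. So at each stage a small change, compactly supported in the open face,
removes the zeros. We extend this change to $L$ by a cutoff in the variables
$t_j$, $j\notin S$, which preserves (a). The resulting homotopy has no zeros on
$\partial L$, as required.

It remains to count the zeros of one admissible section. Fix a unit vector
$\nu\in\su$ and put
\[
\xi_i=t_{i-1}\,h_{i-1}\nu-t_i\,h_i\nu\qquad(i=1,2,3).
\]
This vanishes exactly when all the $t_i$ are equal and each $h_{i-1}^{-1}h_i$ lies
in the stabilizer of $\nu$, and it vanishes transversely. That stabilizer is a
projective line in $SO(3)$. Let $\eta_i$ express the condition that
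$h_{i-1}^{-1}h_i$ lies in a fixed plane transverse to this line. The resulting
section is admissible and has exactly one zero, which is transverse.

The number of boundary points of our compact 1-manifold is therefore congruent to
$\prod|\cT_i|$ mod 2. This is odd by Lemma~\ref{ends}(1), a contradiction.
\end{proof}

\Part{Part 4: The examples.}
Write $n=8k+2c$ or $n=8k+2c+1$, with $k\geq0$ and $0\leq c\leq3$. We build a spin
2-handlebody $W$ with $H_1(W)=0$ and intersection form $kE_8\oplus cH$, and we set
$Y=\partial W$. There are two building blocks.

The first rests on \cite[Theorem 2]{DLM}. That theorem gives
$q_3(\#_bP)=b$ for $P=\Sigma(2,3,5)$, and $q_3(Y')\leq b^-(A)$ for every filling
$A$ of a homology sphere $Y'$. So every filling of $\#_bP$ has $b^-\geq b$.

\begin{lem}\label{sharp}
Let $Q$ be an even unimodular form of the type $kE_8\oplus cH$. There is a
4-manifold $W_Q$, made from one 0-handle and some 2-handles, with intersection form
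$Q$, such that every filling of $\partial W_Q$ has $b^-\geq b^-(Q)$.
\end{lem}

\begin{proof}
If $Q=0$, take $B^4$. Otherwise let $b=8k+c$. Attach 2-handles to $B^4$ along the
split union of $b$ left-handed trefoils with framing $-1$ and $c+1$ unknots with
framing $+1$. The boundary is $\#_bP$. The intersection form is isomorphic to
$Q\oplus\langle1\rangle$, since both forms are odd and indefinite with the same
rank and signature. Slide handles to realize this splitting, and delete the last
handle to obtain $W_Q$. Attaching that handle to a filling of $\partial W_Q$ gives
a filling of $\#_bP$ with the same $b^-$.
\end{proof}

The second block is cut out of $N$.

\begin{lem}\label{block}
For $0\leq c\leq3$, some blowup $N'=N\#\overline{\mathbb{CP}}{}^2\#\cdots\#
\overline{\mathbb{CP}}{}^2$ contains in its interior a 2-handlebody $W_1$ with the
following properties.
\begin{enumerate}
\item $W_1$ has 1-handles $x_0,\dots,x_p$ and has $p+1+2c$ two-handles. For
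$1\leq i\leq p$, one of these is attached along a word $r_i$ that becomes
$x_i^{-1}$ when $x_0$ is set equal to $1$.
\item $H_1(W_1)=0$, and the intersection form of $W_1$ is $cH$.
\item The map $\pi_1(\partial W_1)\to G$ is onto. For
$V=\overline{N'\setminus W_1}$, the map $\pi_1(V)\to G$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{N}(1) there are three orthogonal classes of positive square in
$H_2(N)$. Blow up and subtract distinct exceptional classes from them, to get
orthogonal classes $f_1,f_2,f_3$ of square $1$. Take a handle decomposition of this
blowup with one 0-handle. Let $K$ be the union of the 0- and 1-handles, and let
$x_0,\dots,x_p$ be the free generators of $\pi_1(K)$. By Lemma~\ref{N}(2), after
adding a cancelling pair and sliding we may assume that $x_0$ normally generates
$G$. For $1\leq i\leq p$ there is then a word $r_i$ that is trivial in $G$ and
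equals $x_i^{-1}$ times a product of conjugates of $x_0^{\pm1}$. Since $G$ is
perfect, there is also a word $r_0$ that is trivial in $G$ and homologous to $x_0$
in $K$. The words $r_0,\dots,r_p$ form a basis of $H_1(K)$.

Each $r_i$ is a product of conjugates of attaching words of 2-handles and their
inverses. So it bounds a disc made by banding together parallel copies of their
cores. In the same way, writing $f_i$ as a cellular cycle gives a disc that
represents $f_i$ relative to $K$ and whose boundary is nullhomologous in $K$. Take
two such discs for each $i\leq c$. We use distinct parallel copies and disjoint
bands, and we shrink $K$ by a collar. Then all $p+1+2c$ discs are disjointly and
properly embedded outside $K$. Blow up one interior point of each disc to obtain
$N'$, and let $W_1$ be the union of $K$ with neighborhoods of the proper
transforms.

Property (1) and the vanishing of $H_1(W_1)$ are now clear. The group $H_2(W_1)$
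has a basis of classes $f_i-E_i$ and $f_i-E_i'$ for $i\leq c$, where the $E_i$ and
$E_i'$ are distinct exceptional classes. This is a basis for $cH$.

The maps $\pi_1(\partial W_1)\to\pi_1(W_1)\to G$ are both onto. The manifold $N'$
is obtained from $V$ by attaching 2-handles along the meridians of the discs,
followed by 3- and 4-handles. Each meridian already bounds a punctured exceptional
sphere in $V$. This proves (3).
\end{proof}

If $n$ is even, let $W=W_Q$ with $Q=kE_8\oplus cH$. If $n$ is odd, let
$W_2=W_{kE_8}$ and $U=\partial W_2$. Choose $\ell$ so large that
$2\kappa<\delta(U)$, construct $W_1$ from the corresponding $N$, and let
$W=W_1\natural W_2$. In both cases $W$ is spin with signature $-8k$, and $Y$ is a
homology sphere.

\begin{lem}\label{fillings}
If $n$ is even, then every filling $A$ of $Y$ has $b^-(A)\geq8k+c$. If $n$ is odd,
then there is a nontrivial representation $\rho\colon\pi_1(Y)\to SU(2)$ such that
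every filling $A$ of $Y$ satisfies:
\begin{enumerate}
\item $b^-(A)\geq8k-c$;
\item if $b^+(A)\leq c$, then $\rho$ extends over $\pi_1(A)$;
\item $b^+(A)\geq c$.
\end{enumerate}
\end{lem}

\begin{proof}
The even case is Lemma~\ref{sharp}. Let $n$ be odd, so that $Y=Y_1\#U$ with
$Y_1=\partial W_1$. Attaching a 3-handle to $A$ along the connected sum sphere
gives a manifold $A'$ with boundary $Y_1\sqcup U$, and with the same fundamental
group and intersection form as $A$. Then $A'\cup(-W_1)$ is a filling of $U$ with
$b^-=b^-(A)+c$, so (1) follows from Lemma~\ref{sharp}.

To define $\rho$, consider the sets
\[
\Lambda_i=\{g\in SO(3):\ g\,\alpha_i(\gamma_i^+)\,g^{-1}=\alpha_{i-1}(\gamma_i^-)\},
\qquad i=1,2,3 .
\]
By Lemma~\ref{N}(2), the elements $\alpha_i(\gamma_i^+)$ and
$\alpha_{i-1}(\gamma_i^-)$ are not central. So each $\Lambda_i$ is empty or a
projective line. Choose a plane $\Pi_i$ that meets $\Lambda_i$ in at most one
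point. Suppose that a representation of $G$ restricts to $g_i\alpha_ig_i^{-1}$ on
each $G_i$ and satisfies \eqref{planes}. Then
$g_{i-1}^{-1}g_i\in\Lambda_i\cap\Pi_i$, so the representation is unique up to
conjugation. One exists, by Proposition~\ref{flat} applied to $N$ with a ball
removed. Call it $\rho_N$. Let $\rho$ be the pullback of $\rho_N$ on $\pi_1(Y_1)$,
and let it be trivial on $\pi_1(U)$. It is nontrivial by Lemma~\ref{block}(3).

For (2), let $M=A'\cup_{Y_1}V$. Then $\partial M=\partial N\sqcup U$ and
$H_1(M)=0$. Also $b^+(M)=b^+(A)+3-c\leq3$. Apply Proposition~\ref{flat}, with the
planes just chosen and with paths in $V$ homotopic to those fixed in Part 1. Since
$\pi_1(V)=G$, the resulting representation of $\pi_1(M)$ is conjugate to $\rho_N$
on $V$. It is trivial on $U$. So a conjugate of its restriction to $A'$ extends
$\rho$.

For (3), suppose that $b^+(A)<c$. Choose a loop in $Y$ on which $\rho$ is
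nontrivial, push it into $A$, and surger it. This gives a filling with
$b^+=b^+(A)+1\leq c$ in which the loop is nullhomotopic, contradicting (2).
\end{proof}

\Part{Part 5: Hyperbolicity.}
Inside $Y\times[0,2]$, attach a 1-handle to $Y\times[0,1]$ that is cancelled by an
embedded 2-handle. The new boundary is $Y\#(S^1\times S^2)$. By a theorem of Myers
\cite{Mye}, the attaching circle of the cancelling handle is homotopic there to a
knot $J$ with hyperbolic complement. The homotopy and the core of the cancelling
handle give an immersed disc that is bounded by $J$ and lies outside $Y\times[0,1]$
and the 1-handle. Blow up its double points, and then $t\geq1$ further points on
it. A neighborhood of the proper transform is a 2-handle attached along $J$, whose
framing drops by one each time $t$ increases by one.

The two handles form a homology cobordism $C_t$ from $Y$ to a homology sphere
$Y_t$. By Thurston's Dehn surgery theorem \cite{Thu}, the $Y_t$ are hyperbolic for
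large $t$. Their volumes approach that of the complement of $J$ from below, so
infinitely many of them are distinct. Put $W_t=W\cup C_t$.

Lemma~\ref{fillings} also holds for $Y_t$. The inequalities are invariant under
homology cobordism, so only (2) needs proof. The complement $V_t$ of $C_t$ in the
blowup of $Y\times[0,2]$ is a negative definite cobordism from $Y_t$ to $Y$. As in
Lemma~\ref{block}, the meridian of the 2-handle bounds a punctured exceptional
sphere. Hence $\pi_1(Y)\to\pi_1(V_t)$ is an isomorphism and
$\pi_1(Y_t)\to\pi_1(V_t)$ is onto. So $\rho$ extends uniquely over $V_t$, and it
restricts to a nontrivial representation $\rho_t$ on $Y_t$. If $A$ is a filling of
$Y_t$ with $b^+(A)\leq c$, then $A\cup V_t$ is a filling of $Y$ with the same
$b^+$. Thus $\rho$ extends over it, and $\rho_t$ extends over $A$.

\Part{Part 6: There is no smaller embedding.}
Let $A$ be a spin filling of $Y_t$. Rokhlin's theorem, applied to $A\cup(-W_t)$,
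gives $\sigma(A)=16l-8k$ for some integer $l$. Recall that
$b_2=2b^-+\sigma=2b^+-\sigma$, and that $b_2(A)$ is even.

Suppose that $n$ is even. If $l\geq0$, then $b_2(A)\geq2(8k+c)-8k=n$. If $l<0$,
then $b_2(A)\geq|\sigma(A)|\geq8k+16>n$. So $b_2(A)\geq n$ in both cases.

Suppose that $n$ is odd. If $l\geq1$, then Lemma~\ref{fillings}(1) and $c\leq3$
give
\[
b_2(A)\geq2(8k-c)+16-8k=8k+16-2c>8k+2c=n-1 .
\]
If $l\leq0$, then Lemma~\ref{fillings}(3) gives $b_2(A)\geq2b^+(A)+8k\geq n-1$, and
equality forces $b^+(A)=c$. So $b_2(A)\geq n-1$ in both cases, and if equality
holds then $\rho_t$ extends over $A$.

Now let $Y_t$ embed in a closed simply connected spin 4-manifold $X$. By
Mayer--Vietoris, $X=A_1\cup(-A_2)$ for two spin fillings $A_1$ and $A_2$, and
$b_2(X)=b_2(A_1)+b_2(A_2)$. For even $n$ this gives $b_2(X)\geq2n$. For odd $n$,
the inequality $b_2(X)<2n$ would force $b_2(A_1)=b_2(A_2)=n-1$. Then $\rho_t$ would
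extend over both sides, and van Kampen's theorem would give a nontrivial
representation of $\pi_1(X)=1$. So $b_2(X)\geq2n$ in this case too.

\Part{Part 7: The double, after at most one surgery, is $\#_nS^2\times S^2$.}
The double of $W_t$ is $\partial(W_t\times I)$, and it contains $Y_t$ as
$\partial W_t\times\{\frac12\}$. We work with 5-dimensional handles. The attaching
circles of 2-handles then lie in a 4-manifold, where homotopy implies isotopy. In
particular, the two handles of $C_t\times I$ cancel. Also, a spin 5-manifold made
from one 0-handle and $n$ two-handles is $\natural_nS^2\times B^3$, whose boundary
is $\#_nS^2\times S^2$.

If $n$ is even, then $W\times I$ is already of this form. If $n$ is odd, attach one
more 2-handle to $W_t\times I$, along a circle in the interior of $W_1\times\{1\}$
that runs once over $x_0$ and over no other 1-handle. Choose the framing for which
the spin structure extends. On the boundary this is a surgery disjoint from $Y_t$,
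so $Y_t$ still embeds. The handles of $C_t\times I$ cancel as before, and the new
handle cancels $x_0$. By Lemma~\ref{block}(1), the handle along $r_i$ is then
attached along $x_i^{-1}$ for $1\leq i\leq p$, so these $p$ pairs cancel as well.
No 1-handles are left. The remaining 2-handles are $1+2c$ from $W_1$ and $8k$ from
$W_2$, which makes $n$ in all. The boundary is therefore $\#_nS^2\times S^2$.
Together with Parts 5 and 6, this proves the theorem. \qed

\end{document}
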